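\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
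\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Lieb--Robinson bounds for anharmonic lattices]{Lieb--Robinson bounds and intrinsic metric for quantum anharmonic lattices with polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lieb--Robinson bound in operator norm for harmonically coupled quantum oscillators in any confining polynomial potential of degree at least four. This includes the lattice $\phi^4$ model in every dimension and at every coupling. The velocity depends neither on the state nor on its energy, and the finite-volume dynamics converge in norm to a group of automorphisms. The proof is an exponentially weighted estimate in the intrinsic metric of a single oscillator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\Gamma,d)$ be a countable metric space in which every ball is finite, for instance a Euclidean lattice with its graph distance. For finite $\La\subset\Gamma$ let $\cH_\La=L^2(\R^\La)$, with position and momentum operators $q_x$ and $p_x=-i\partial/\partial q_x$. Given a real polynomial $V$ of degree $2k\ge4$ with positive leading coefficient, and a real symmetric matrix $K$, we consider the Hamiltonian
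\begin{equation}\label{eq:H}
H_\La=\sum_{x\in\La}\Big(\frac{p_x^2}{2}+V(q_x)\Big)+\frac12\sum_{x,y\in\La}K_{xy}\,q_xq_y .
\end{equation}
It is essentially self-adjoint on the Schwartz space and generates the Heisenberg dynamics
\[
\tau^\La_t(A)=e^{itH_\La}Ae^{-itH_\La}.
\]
This is the \emph{quantum anharmonic crystal}. If $V$ is an even quartic and $-K$ is the lattice Laplacian, it is the \emph{lattice $\phi^4$ model}.

For spin systems, Lieb and Robinson \cite{LR72} showed that the commutator of two distant observables is exponentially small outside a cone in space-time. Their estimate is also the standard route to the dynamics in infinite volume. Both questions, a finite speed of propagation and the existence of the infinite-volume dynamics, have been open for \eqref{eq:H}. The coupling is unbounded, so the argument for spins does not apply, and $V''$ is unbounded, so the model is not a perturbation of a harmonic one. The lack of a dynamics is one reason why the equilibrium theory of the model is formulated through path measures, see \cite{AKKR09}.

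Our main result, Theorem~\ref{thm:main} below, answers both questions. For a smooth bounded observable $A$ at a site $x$ and an arbitrary bounded observable $B$ supported in $Y$, it gives
\[
\big\|[\tau_t^\La(A),B]\big\|\le C_A\,\|B\|\,e^{v|t|-\mu d(x,Y)}
\]
uniformly in $\La$ and $Y$, together with norm convergence of $\tau^\La_t(A)$ as $\La\uparrow\Gamma$. For non-smooth $A$ we obtain a linear light cone in every state of finite energy at the single site $x$.

The closest earlier work is that of Nachtergaele, Raz, Schlein and Sims \cite{NRSS09}. They treat arbitrary on-site Hamiltonians with bounded interactions, and harmonic lattices perturbed by potentials with bounded second derivative, under a Fourier integrability condition. For perturbations of this kind the infinite-volume dynamics was constructed in \cite{ALN10,NSSSZ10}; see also \cite{Bu17}. Light cones for Bose--Hubbard models \cite{FLS22,YL22,KVS24} depend on the state and use conservation of the particle number, which \eqref{eq:H} lacks. Some bosonic models have no linear light cone at all \cite{EG09}. For classical anharmonic lattices the dynamics was constructed in \cite{LLL77}, and the bounds of \cite{MPPT78,BCDM07} on the spread of a perturbation are superlinear; for the quartic lattice in equilibrium, \cite{BCDM07} gives $t$ times a power of $\log t$. To our knowledge, no state-independent Lieb--Robinson bound was known for \eqref{eq:H} with any $k\ge2$.

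The method has an analogue in the work of Andres, Deuschel and Slowik \cite{ADS19} on random walks with unbounded conductances. They apply Davies' exponential perturbation \cite{Da93} in an intrinsic metric, described by a class of test functions. In that metric the cost of the perturbation is bounded however large the conductances are, and a separate comparison theorem leads back to the usual distance. Here the unbounded coefficient is $V''(q_x)$, and the metric to be adapted is the one on the phase space of each oscillator. We use $d\theta^2+d\om^2$, where $\theta$ is the angle and $\om$ the frequency. As in Connes' distance formula \cite{Co89}, it enters through commutators with test functions.

The force exerted by a very energetic neighbour is still unbounded in this metric, but it oscillates rapidly. We remove it by a shift of the momentum. Such shifts were used by Hairer and Mattingly \cite{HM09} for finite classical chains coupled to heat baths. We need a self-consistent version at all sites at once, which is exact and survives quantisation.

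Section~\ref{sec:metric} deals with a single oscillator and proves a comparison theorem for commutators. Section~\ref{sec:LR} contains the main results and their proofs. The letter $C$ stands for a finite constant whose value may vary. In Section~\ref{sec:metric} and in Sections~\ref{sec:corr} and~\ref{sec:apriori} it depends only on $k$, on the leading coefficient of $V$ and on the orders of the symbol norms involved, unless it carries a subscript.

\section{Comparison result for the intrinsic metric of an oscillator}\label{sec:metric}

\subsection{Preliminaries}
For $z=(q,p)\in\R^2$ put $\jz=(1+q^{2k}+p^2)^{1/2k}$. Let $S^m$ be the space of smooth functions $f$ for which all the norms
\[
\|f\|_{m,N}=\sum_{\gamma_1+\gamma_2\le N}\frac1{\gamma_1!\,\gamma_2!}\,\sup_z\,\jz^{\gamma_1+k\gamma_2-m}\,\big|\partial_q^{\gamma_1}\partial_p^{\gamma_2}f(z)\big|
\]
are finite, and write $\|f\|_N=\|f\|_{0,N}$. Thus $q\in S^1$ and $p\in S^k$. By the Leibniz rule, $\|fg\|_{m+m',N}\le\|f\|_{m,N}\|g\|_{m',N}$. Since $\jz$ is Lipschitz, a translation by $\zeta\in\R^2$ increases each norm by a factor of at most $C(1+|\zeta|)^C$.

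For $\hbar\in(0,1]$ let $\Op f$ be the Weyl quantisation of $f$, with $p=-i\hbar\,\partial_q$. The metric $\jz^{-2}dq^2+\jz^{-2k}dp^2$ is slowly varying and temperate, with Planck function $\jz^{-k-1}$. The Weyl calculus \cite[Theorems 18.5.4, 18.6.2 and 18.6.3]{Ho85} therefore gives the following, uniformly in $\hbar$.
\begin{itemize}
\item[(W1)] $\Op f$ preserves $\cS=\cS(\R)$ and $\cS'$ for $f\in S^m$. There is $M_0$ such that $\|\Op f\|\le C\|f\|_{M_0}$ for $f\in S^0$.
\item[(W2)] If $f\in S^m$ and $g\in S^{m'}$, then $\Op f\Op g=\Op(f\#g)$ with
\[
\hbar^{-1}(f\#g-fg)\in S^{m+m'-k-1}.
\]
Each norm of this remainder is bounded by $C\|f\|_{m,N}\|g\|_{m',N}$ for some $N$.
\end{itemize}
Commutators with unbounded operators are understood as quadratic forms.

A dilation will reduce the general model to the following situation.

\begin{assumption}\label{ass:small}
We have $\hbar\le\ve$ and $V(q)=\lambda q^{2k}+\sum_{j<2k}c_jq^j$ with $\lambda>0$ and $|c_j|\le\ve$.
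\end{assumption}

Here $\ve=\ve(k,\lambda)>0$ is small and will be decreased finitely many times. The constants $C$ do not depend on it. Set
\[
h=\frac{p^2}2+V(q),\quad \cL_0=p\,\partial_q-V'(q)\,\partial_p,\quad \al=(2+h)^{1/2k},\quad g_1=\frac q\al,\quad g_2=\frac p{\al^k}.
\]
Then $\al$ is comparable to $\jz$ and $\cL_0\al=0$. For $s\in\mathbb C$ we have $\al^s\in S^{\operatorname{Re}s}$, with norms growing polynomially in $\operatorname{Im}s$. In particular $g_1,g_2\in S^0$.

\begin{lemma}\label{lem:angle}
Under Assumption~\ref{ass:small} there are symbols with the following properties, all bounds being uniform in the $c_j$.
\begin{itemize}
\item[(i)] $\om\in S^{k-1}$ is real and $\cL_0\om=0$.
\item[(ii)] $\Phi\in S^{2-k}$ is real and $q-\cL_0\Phi\in S^0$.
\item[(iii)] $g_j=\sum_{\ell\in\Z}g_{j,\ell}$ for $j=1,2$, where every $S^0$-norm of $g_{j,\ell}$ and of $\cL_0g_{j,\ell}-i\ell\om g_{j,\ell}$ is finite and decays faster than any power of $|\ell|$.
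\end{itemize}
\end{lemma}

\begin{proof}
Let $E\ge1/2$ and $r=E^{1/2k}$. The map $(q,p)\mapsto(q/r,p/r^k)$, with time multiplied by $r^{k-1}$, carries the flow of $h$ near $\{h=E\}$ to the flow of $h^{(r)}$ near $\{h^{(r)}=1\}$. Here $h^{(r)}$ has the lower coefficients $c_jr^{j-2k}$, of modulus at most $2\ve/r$. For small $\ve$ the curve $\{h^{(r)}=1\}$ is a single periodic orbit without critical points.

For $h(z)\ge1/2$, let $\om_0(z)$ be the angular frequency of the orbit through $z$, and let $R_\theta z$ be the point reached after time $\theta/\om_0(z)$. In the rescaled variables both depend smoothly on the point and on the coefficients, which range over a compact set. Scaling back, we find that on $\{h\ge1/2\}$ the functions $\om_0^{\pm1}$ satisfy the estimates of $S^{\pm(k-1)}$. Likewise, for $g\in S^m$, all $\theta$-derivatives of $g\circ R_\theta$ satisfy those of $S^m$. So the functions
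\[
g^{(\ell)}=\frac1{2\pi}\int_0^{2\pi}(g\circ R_\theta)\,e^{-i\ell\theta}\,d\theta
\]
satisfy the estimates of $S^m$ with rapid decay in $\ell$. They sum to $g$, and $\cL_0g^{(\ell)}=i\ell\om_0g^{(\ell)}$. The orbit average $q^{(0)}$ equals $r$ times its rescaled counterpart, which by symmetry vanishes when the lower coefficients do. As these are $O(1/r)$, the function $q^{(0)}$ satisfies the estimates of $S^0$.

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The assertions hold with
\[
\om=\vartheta(2h)\,\om_0,\qquad \Phi=\vartheta(h)\sum_{\ell\ne0}\frac{q^{(\ell)}}{i\ell\om_0},\qquad g_{j,\ell}=\vartheta(h)g_j^{(\ell)}+\mathbf 1_{\{\ell=0\}}(1-\vartheta(h))g_j .\qedhere
\]
\end{proof}

\begin{remark}
In terms of angle and frequency the flow reads $\dot\theta=\om$, $\dot\om=0$. It therefore expands the metric $d\theta^2+d\om^2$ at a rate that does not depend on the energy. At high energy, $\al$, $\om$ and the elements of $S^0$ are Lipschitz in this metric, whereas $q$ and $p$ are not. The former will be our test functions.
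\end{remark}

Put $a=\Op\al$ and $\Omega=\Op\om$. By (W2), both $a\Op(1/\al)$ and $\Op(1/\al)\,a$ are within $C\hbar$ of the identity. So, for small $\ve$, the operator $a$ is essentially self-adjoint on $\cS$ and $\|a^{-1}\|\le C$. The usual parametrix construction shows that $a^{-1}$ and $(1+sa^2)^{-1}$, $s>0$, preserve $\cS$, and that the norms $\|a^l\varphi\|$, $l\ge0$, generate the topology of $\cS$. Finally, any $f\in S^k$ can be written as $f_0+f_1q^k+f_2p$ with $f_0,f_1,f_2\in S^0$, so that (W2) gives
\begin{equation}\label{eq:relbd}
\|\Op f\,\varphi\|^2\le C_f\,\big\langle\varphi,(1+q^{2k}+p^2)\varphi\big\rangle .
\end{equation}

\subsection{Comparison of commutators}
The next theorem says that three test functions control all the bounded ones. It will prevent a loss of derivatives in the a-priori estimate.

\begin{theorem}\label{thm:comp}
There is $M\ge M_0$ such that the following holds under Assumption~\ref{ass:small}. Let $\mathcal K$ be a Hilbert space and let $B$ be a bounded self-adjoint operator on $L^2(\R)\otimes\mathcal K$ for which $[B,a]$ is bounded. Then, for all $f\in S^0$,
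\[
\|[B,\Op f]\|\le C\,\|f\|_M\,\Big(\|[B,a]\|+\|[B,\Op g_1]\|+\|[B,\Op g_2]\|\Big).
\]
\end{theorem}

\begin{proof}
Write $\delta=[B,\cdot\,]$; identities are between forms on the algebraic tensor product $\cS\otimes\mathcal K$. Let $M$ be large, as specified below. Let $D$ be the sum of the three norms on the right, and put
\[
D'=\sup_{\|f\|_M\le1}\|\delta(\Op f)\|\le C\|B\|,\qquad E=D+\hbar D'.
\]
It suffices to prove $D'\le CE$, because $C\hbar D'$ can then be absorbed.

\emph{Step 1: position and momentum.} For $m\in\{1,k\}$ let
\[
I_m=\{(m,0)\}\cup\{(i,l):i,l\ge0,\ i+l\le m-1\}.
\]
Say that a form is of type $m$ and size $s$ if it equals $\sum_{(i,l)\in I_m}a^iY_{il}a^l$ with $\|Y_{il}\|\le s$. By (W2),
\[
q=a\Op g_1+\hbar\Op r_1,\qquad p=a^k\Op g_2+\hbar\Op r_2,
\]
with $r_1,r_2$ bounded in $S^0$. Apply $\delta$ and the Leibniz rule. Since $[a,\Op S^0]\subset\Op S^0$, powers of $a$ can be moved past $\Op g_2$ at the price of lower powers. Hence $\delta(q)$ is of type $1$ and $\delta(p)$ is of type $k$, both of size $CE$.

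\emph{Step 2: Weyl operators.} Fix $j\ge0$. For $\xi\in\R^2$ let $X=2^{-j}\xi_1q+2^{-kj}\xi_2p$. Then
\[
\delta(e^{iX})=i\int_0^1e^{isX}\delta(X)\,e^{i(1-s)X}\,ds .
\]
For $|s|\le1$ we have $e^{isX}ae^{-isX}=a+\Op(\al(\cdot+\zeta)-\al)$ for some $|\zeta|\le|\xi|$. The last symbol lies in $S^0$, with norms polynomial in $|\xi|$. So multiplication by these unitaries, on either side, preserves the types and multiplies the size by at most $C(1+|\xi|)^{m_1}$, where $m_1$ does not depend on $M$. Consequently, if
\[
g(q,p)=\int\hat g(\xi)\,e^{i(2^{-j}\xi_1q+2^{-kj}\xi_2p)}d\xi,\qquad |\hat g(\xi)|\le C(1+|\xi|)^{-m_1-4},
\]
then $\|\Op g\|\le C$ and
\begin{equation}\label{eq:type}
\delta(\Op g)=\sum_{m\in\{1,k\}}2^{-jm}\sum_{(i,l)\in I_m}a^i\,Y_{mil}\,a^l,\qquad\|Y_{mil}\|\le CE .
\end{equation}

\emph{Step 3: dyadic pieces.} Let $\|f\|_M\le1$. With a smooth dyadic partition of unity, write $f=\sum_{j\ge0}f_j$, where $\jz$ is comparable to $2^j$ on the support of $f_j$. Then $\|f_j\|_{m,M}\le C2^{-jm}$ for each fixed $m$. Put
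\[
Z_0=(1+4^{-j}a^2)^{-1},\qquad Z=Z_0^k,\qquad \Op f_j'=Z^{-1}\Op f_j\,Z^{-1}.
\]
Let $N=m_1+4$. By (W2), if $M$ is large enough, then $\|f_j'\|_{m,N}\le C2^{-jm}$ for all integers $|m|\le kN+k+2$. Taking $m=\gamma_1+k\gamma_2$ and $m=\gamma_1+k\gamma_2-k-2$ gives
\[
|\partial_q^{\gamma_1}\partial_p^{\gamma_2}f_j'|\le C\,2^{-j(\gamma_1+k\gamma_2)}\min\big\{1,(2^j/\jz)^{k+2}\big\},\qquad\gamma_1+\gamma_2\le N.
\]
The set $\{\jz\le r\}$ has area $O(r^{k+1})$. So the derivatives of $f_j'(2^jq,2^{kj}p)$ up to order $N$ are bounded in $L^1(\R^2)$, and Step~2 applies to $g=f_j'$.

By the spectral theorem, $\|a^iZ\|\le C2^{ij}$ for $0\le i\le2k$. From
\[
\delta(Z_0)=-4^{-j}Z_0\big(a\,\delta(a)+\delta(a)\,a\big)Z_0
\]
we get $\|\delta(Z)\|\le C2^{-j}E$ and $\|a\,\delta(Z)\|\le CE$. Now
\[
Q_j:=\delta(\Op f_j)=\delta(Z)\Op f_j'\,Z+Z\Op f_j'\,\delta(Z)+Z\,\delta(\Op f_j')\,Z .
\]
Insert \eqref{eq:type} in the last term. For $(i,l)\in I_m$ we have $\max(i-1,0)+l\le m-1$ and $i+1+l\le m+1$. Together with $\|a^{-1}\|\le C$ this yields
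\[
\|a^{-1}Q_j\|\le C2^{-j}E,\qquad\|aQ_j\|\le C2^jE .
\]
The same bounds hold for $Q_j^*=-\delta(\Op\bar f_j)$. Writing $Q_i^*Q_j=(aQ_i)^*(a^{-1}Q_j)$ for $i\le j$, and similarly for the adjoints, we obtain
\[
\|Q_i^*Q_j\|+\|Q_iQ_j^*\|\le C2^{-|i-j|}E^2 .
\]
By the Cotlar--Stein lemma the partial sums of $\sum_jQ_j$ have norm at most $CE$. They converge weakly to $\delta(\Op f)$, so $D'\le CE$.
\end{proof}

\section{Lieb--Robinson bounds}\label{sec:LR}

We return to the model \eqref{eq:H}, with $\hbar=1$, and write $\Op_xf$ for $\Op f$ acting at the site $x$.

\begin{assumption}\label{ass:model}
$V$ is a real polynomial of degree $2k\ge4$ with positive leading coefficient. The matrix $K$ is real and symmetric, and for some $\mu>0$,
\[
\|K\|_\mu:=\sup_{x\in\Gamma}\sum_{y\in\Gamma}|K_{xy}|\,e^{\mu d(x,y)}<\infty .
\]
\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:model} there are $M$, $C$ and $v$, depending only on $V$ and $\|K\|_\mu$, such that the following hold for all finite $\La\subset\Gamma$, $x\in\La$, $f\in S^0$ and $t\in\R$.
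\begin{itemize}
\item[(i)] If $x\in\La'\subset\La$, then
\[
\big\|\tau_t^\La(\Op_xf)-\tau_t^{\La'}(\Op_xf)\big\|\le C\,\|f\|_M\,e^{v|t|-\mu d(x,\La\setminus\La')}.
\]
\item[(ii)] If $Y\subset\La\setminus\{x\}$ and $B$ is any bounded operator on $\cH_Y$, then
\[
\big\|[\tau_t^\La(\Op_xf),B]\big\|\le 2C\,\|f\|_M\,\|B\|\,e^{v|t|-\mu d(x,Y)}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
(i) For bounded finite-range couplings on a Euclidean lattice, every $\mu$ is allowed. No smallness, convexity or sign condition is imposed. Products of observables at several sites are covered by telescoping.

(ii) The condition $k\ge2$ cannot be dropped. Suppose that $V$ is quadratic and that the classical solution at $x$ and time $t$ depends on the initial value of $q_y$. Conjugating by a large translation $B$ of $q_y$ then translates the symbol $f$ arbitrarily far. So for compact $\Op f$ the supremum of the commutator norm over unitaries $B$ at $y$ is at least $\|\Op f\|$, whatever the distance.

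(iii) The proof uses the integrability of a single oscillator and the linearity of the coupling. Vector-valued oscillators and anharmonic couplings are not covered.
\end{remark}

Let $\mathfrak B$ be the norm closure of $\bigcup_\La\mathcal B(\cH_\La)$. Conjugation by $e^{itH_\La}$ extends $\tau^\La_t$ to an automorphism of $\mathfrak B$.

\begin{coro}\label{cor:limit}
Under Assumption~\ref{ass:model}, let $\mathfrak A$ be the set of $A\in\mathfrak B$ for which
\[
\tau_t(A)=\lim_{\La\uparrow\Gamma}\tau_t^\La(A)
\]
exists in norm for every $t$. Then $\mathfrak A$ is a unital $C^*$-algebra. It contains $\Op_xf$ for all $x$ and all $f\in S^0$, and all compact operators on every $\cH_\La$. Moreover, $(\tau_t)_{t\in\R}$ is a group of automorphisms of $\mathfrak A$.
\end{coro}

\begin{proof}
The maps $\tau^\La_t$ are isometric $*$-homomorphisms, so $\mathfrak A$ is a unital $C^*$-algebra. It contains $\Op_xf$ by Theorem~\ref{thm:main}(i). Tensor products of operators with Schwartz symbols span a dense set of compact operators. For $A\in\mathfrak A$,
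\[
\|\tau^\La_s(\tau_t(A))-\tau^\La_{s+t}(A)\|=\|\tau_t(A)-\tau^\La_t(A)\|\longrightarrow0 .
\]
Hence $\tau_t(A)\in\mathfrak A$ and $\tau_s\tau_t=\tau_{s+t}$.
\end{proof}

We do not claim that $t\mapsto\tau_t(A)$ is norm continuous. The smoothness of the observable at $x$ can be traded for an energy bound at that site.

\begin{coro}\label{cor:state}
Under Assumption~\ref{ass:model} there are $C,c>0$ such that the following holds. Let $x\in\La'\subset\La$, let $A$ be any bounded operator on $\cH_{\{x\}}$, and let $\varrho$ be a density matrix on $\cH_\La$ with $E=\tr\varrho\,(p_x^2+q_x^{2k})<\infty$. Then
\[
\big|\tr\varrho\,\big(\tau^\La_t(A)-\tau_t^{\La'}(A)\big)\big|\le C\,\|A\|\,\big(1+|t|+\sqrt E\big)\,e^{c\,(v|t|-\mu d(x,\La\setminus\La'))}.
\]
\end{coro}

An operation on $\La\setminus\La'$ changes neither $E$ nor the expectation of $\tau_t^{\La'}(A)$. So twice this bound limits any signal sent from that region to $x$.

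In the next two subsections Assumption~\ref{ass:small} is in force, $\|K\|_\mu\le\ve^2$, and $\La$ is fixed. To treat all subsets of $\La$ at once we add a switch at every site. Thus we work on $\bigotimes_{x\in\La}(L^2(\R)\otimes\mathbb C^2)$, let $n_x\in\{0,1\}$ be the diagonal projection on the factor $\mathbb C^2$ at $x$, and put
\[
H=\sum_{x\in\La}\Big(\frac{p_x^2}2+V(q_x)\Big)+\frac12\sum_{x,y\in\La}J_{xy}\,q_xq_y,\qquad J_{xy}=K_{xy}n_xn_y .
\]
We write $U_t=e^{itH/\hbar}$ and $\tau_t(A)=U_tAU_{-t}$. The $n_x$ are conserved, and in the sector $n=\mathbf 1_{\La'}$ observables in $\La'$ evolve under $H_{\La'}$. Symbols may now depend on $n$. They are quantised sector by sector, and the norm of a one-site symbol is the maximum over the two values of its switch.

\subsection{Corrected test functions}\label{sec:corr}
Since $H$ is a polynomial, the Moyal expansion terminates. For every tempered symbol $g$ we have, as forms on the Schwartz space,
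\begin{equation}\label{eq:moyal}
\frac i\hbar[H,\Op g]=\Op\Big(\cL g+\sum_{y}\mathcal Q_yg\Big),
\end{equation}
where
\[
\cL=\sum_y\Big(p_y\partial_{q_y}-\Big(V'(q_y)+\sum_wJ_{yw}q_w\Big)\partial_{p_y}\Big)
\]
is the classical generator, and $\mathcal Q_y$ acts at $y$ as a fixed linear combination of the operators $\hbar^{j-1}V^{(j)}(q)\partial_p^j$ with odd $j\ge3$. Note that $\mathcal Q$ maps $S^m$ to $S^{m-k-3}$.

Let $M$ be as in Theorem~\ref{thm:comp}. Fix $\Theta\ge2$ and $M'\ge M$ such that, for $f\in S^0$,
\begin{equation}\label{eq:Theta}
\|\Op f\|\le\tfrac12\Theta\,\|f\|_M,\qquad\|\mathcal Qf\|_M+\|\om\#f-\om f\|_M\le C\,\|f\|_{M'} .
\end{equation}
This is possible by (W1) and (W2). For a function $g$ on $(\R^2\times\{0,1\})^\La$ and $x\in\La$ define
\[
\|g\|_x=\inf\sum_j|s_j|\,\exp\Big(\mu\max_{y\in X_j}d(x,y)\Big)\prod_{y\in X_j}\big(\Theta\,\|f_{j,y}\|_M\big).
\]
The infimum runs over all countable representations $g=\sum_js_j\prod_{y\in X_j}f_{j,y}(q_y,p_y,n_y)$ with $s_j\in\mathbb C$, $X_j\subset\La$ and $f_{j,y}\in S^0$. The maximum over the empty set is $0$. Let $\tn g_x$ be defined in the same way with $(M',2\Theta)$ in place of $(M,\Theta)$.

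Both norms dominate $\sup|g|$ and $\|\Op g\|$, and $\|g\|_x\le\tn g_x$. Both are submultiplicative and complete, so each defines a unital commutative Banach algebra. Functions with $\tn g_x<\infty$ are $C^{M'}$ with bounded derivatives. Since $\tn g_x\le e^{\mu d(x,y)}\tn g_y$,
\begin{equation}\label{eq:sumJ}
\tn{\textstyle\sum_yJ_{xy}\,g\,g'_y}_x\le C\ve^2\,\tn g_x\max_y\tn{g_y'}_y .
\end{equation}
Applying \eqref{eq:Theta} to the individual factors, and using $|X|\le2^{|X|}$, we also get
\begin{equation}\label{eq:quantum}
\Big\|\sum_y\mathcal Q_yg\Big\|_x\le C\tn g_x,\qquad \Op(\om_xg)=\Omega_x\Op g+\Op g'\ \text{ with }\ \|g'\|_x\le C\tn g_x .
\end{equation}
A subscript $x$ on a one-site symbol or operator indicates the site where it acts.

Our test functions form the family
\[
\cG=\{\al,\om\}\cup\{g_{j,\ell}:j=1,2,\ \ell\in\Z\}.
\]
Set $\nu_\al=\nu_\om=0$ and $\nu_{g_{j,\ell}}=\ell$. Each $f\in\cG$ lies in $S^m$ with $m\le k-1$, where $m=0$ if $\nu_f\ne0$, and $r_f=\cL_0f-i\nu_f\om f$ lies in $S^0$. By Lemma~\ref{lem:angle}, the numbers
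\[
c_f=(1+|\nu_f|)\,\|f\|_{m,M'+2k}+\|r_f\|_{M'}
\]
satisfy $\sum_{f\in\cG}(1+|\nu_f|)\,c_f\le C$.

\begin{prop}\label{prop:corr}
For small $\ve$ there are symbols $T_xf$, for $x\in\La$ and $f\in\cG$, which are real if $f$ is real and satisfy
\begin{gather}
\tn{T_xf-f_x}_x\le C\ve\,c_f,\label{eq:close}\\
\frac i\hbar[H,\Op T_xf]=i\nu_f\,\Omega_x\Op T_xf+\Op\rho_{x,f},\qquad\|\rho_{x,f}\|_x\le Cc_f .\label{eq:eom}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: shifting the momentum.} Let $\beta=(\beta_x)_{x\in\La}$ be real functions with $\tn{\beta_x}_x\le1$. Put $b_x=\ve\al_x^{2-k}\beta_x$ and $\kappa(\eta)=\pi^{-1/2}e^{-\eta^2}$. For any $f\in S^m$ define
\[
T_xf=\int f(q_x,p_x-b_x-\ve\eta)\,\kappa(\eta)\,d\eta=\int f(q_x,p_x-\ve\eta)\,\kappa(\eta-b_x/\ve)\,d\eta .
\]
As $\al^{2-k}\in S^0$, we have $\tn{b_x/\ve}_x\le C$. The exponential series then gives
\[
\tn{\kappa(\eta-b_x/\ve)}_x\le Ce^{-\eta^2/2},
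\]
and the same bound holds for the Lipschitz constant of this element as a function of $\beta_x$. Moreover, $f(q,p-\ve\eta)-f(q,p)$ belongs to $S^{m-k}$, with $M'$-th norm at most $C\ve(1+|\eta|)^C\|f\|_{m,M'+1}$. The second formula for $T_xf$ therefore yields
\begin{equation}\label{eq:T}
\tn{\al_x^{-m}T_xf}_x\le C\|f\|_{m,M'},\qquad\tn{\al_x^{k-m}(T_xf-f_x)}_x\le C\ve\|f\|_{m,M'+1}.
\end{equation}
Also, $\al_x^{-m}T_xf$ is Lipschitz in $\beta_x$ with constant $C\|f\|_{m,M'}$. This proves \eqref{eq:close} for every such $\beta$.

Define the residual force
\[
F_x=-\sum_yJ_{xy}q_y-\cL b_x .
\]
With $P=p_x-b_x-\ve\eta$ we have $\cL q_x=P+b_x+\ve\eta$ and $\cL P=-V'(q_x)+F_x$. Differentiating the first formula for $T_xf$ and integrating by parts in $\eta$, we obtain
\begin{equation}\label{eq:LT}
\cL T_xf=T_x\cL_0f+\cD_xf,\qquad\cD_xf=\cD_x^0f+F_x\,T_x\partial_pf,
\end{equation}
where $\cD^0_xf=b_x\,T_x\partial_qf-\frac12\ve^2\,T_x\partial_p\partial_qf$. By \eqref{eq:T},
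\begin{equation}\label{eq:D}
\tn{\al_x^{k-1-m}\cD_x^0f}_x+\tn{\al_x^{k-m}T_x\partial_pf}_x\le C\|f\|_{m,M'+2}.
\end{equation}
So we need to choose $\beta$ in such a way that $\tn{F_x/\al_x}_x\le C$.

\emph{Step 2: the choice of $\beta$.} If $k=2$, let $\chi\equiv1$. If $k\ge3$, let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $z,z'\in\R^2$ put
\[
u=\log\big(\al(z')/\al(z)\big),\qquad\Psi(z,z')=\chi(u)\,\Phi(z').
\]
The function $e^{(2-k)u}\chi(u)$ is constant or Schwartz. So it equals $\int e^{isu}\sigma(ds)$ for a complex measure $\sigma$ whose total variation has all moments. Hence
\[
\Psi(z,z')=\int\varphi_s(z)\,\varphi'_s(z')\,\sigma(ds),\qquad\varphi_s=\al^{2-k-is}\in S^{2-k},\quad\varphi_s'=\al^{k-2+is}\Phi\in S^0,
\]
and the norms of $\varphi_s$ and $\varphi_s'$ grow polynomially in $s$.

For a function of $(z,z')$, let $T_{xy}$ denote the double integral which applies $T_x$ in $z$ and $T_y$ in $z'$. Thus $T_{xy}(f\otimes f')=T_xf\cdot T_yf'$, also when $x=y$. We require
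\begin{equation}\label{eq:b}
b_x=-\sum_yJ_{xy}\,T_{xy}\Psi .
\end{equation}
Equivalently,
\[
\beta_x=-\frac1\ve\sum_yJ_{xy}\int\big(\al_x^{k-2}\,T_x\varphi_s\big)\,T_y\varphi_s'\;\sigma(ds).
\]
Consider the right side as a map on real families with $\max_x\tn{\beta_x}_x\le1$. It is real because $\Psi$ is. By \eqref{eq:sumJ} and Step~1, both its norm and its Lipschitz constant are at most $C\ve$. For small $\ve$ it therefore has a fixed point, which we use from now on.

\emph{Step 3: the residual force.} By \eqref{eq:LT} and $\cL_0\varphi_s=0$,
\[
\cL T_{xy}\Psi=T_{xy}\big[\chi(u)\,\cL_0\Phi(z')\big]+\int\big(\cD_x\varphi_s\cdot T_y\varphi_s'+T_x\varphi_s\cdot\cD_y\varphi_s'\big)\,\sigma(ds).
\]
With $r=q-\cL_0\Phi\in S^0$ we write
\[
\chi(u)\,\cL_0\Phi(z')=q'-r(z')-\Psi_1(z,z'),\qquad\Psi_1=\al(z)\cdot e^u(1-\chi(u))\cdot(\al^{-1}\cL_0\Phi)(z').
\]
The function $e^u(1-\chi(u))$ is Schwartz, and $\al^{-1}\cL_0\Phi\in S^0$. So, exactly as for $\Psi$, the function $\Psi_1$ is an integral of products of a symbol in $S^1$ and a symbol in $S^0$.

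Now $T_{xy}q'=q_y$. When we insert \eqref{eq:b} into the definition of $F_x$, the terms $J_{xy}q_y$ therefore cancel exactly, and
\[
F_x=\sum_yJ_{xy}\Big(-T_yr-T_{xy}\Psi_1+\int\big(\cD_x\varphi_s\cdot T_y\varphi_s'+T_x\varphi_s\cdot\cD_y\varphi_s'\big)\,\sigma(ds)\Big).
\]
Divide by $\al_x$ and put $\hat F_x=F_x/\al_x$. This gives a linear system $\hat F=G+\mathsf M\hat F$, where $G$ collects the terms without $F$ and
\[
(\mathsf M\hat F)_x=\sum_yJ_{xy}\int\Big(T_x\partial_p\varphi_s\cdot T_y\varphi_s'\cdot\hat F_x+\al_x^{-1}T_x\varphi_s\cdot\al_yT_y\partial_p\varphi_s'\cdot\hat F_y\Big)\,\sigma(ds).
\]
By \eqref{eq:sumJ}, \eqref{eq:T} and \eqref{eq:D}, we have $\max_x\tn{G_x}_x\le C\ve^2$. Likewise $\mathsf M$ has norm at most $C\ve^2$, both for the norm $\max_x\tn{\cdot}_x$ and, at each point of phase space, as a matrix on $\ell^\infty(\La)$. For small $\ve$, the second bound shows that $\hat F=\sum_{j\ge0}\mathsf M^jG$ pointwise, and the first then gives $\tn{\hat F_x}_x\le C$. In view of \eqref{eq:D},
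\begin{equation}\label{eq:Dfinal}
\tn{\cD_xf}_x\le C\|f\|_{m,M'+2}\qquad\text{if }f\in S^m,\ m\le k-1 .
\end{equation}

\emph{Step 4: conclusion.} Let $f\in\cG$. By \eqref{eq:LT},
\[
\cL T_xf=i\nu_f\,\om_xT_xf+i\nu_f\big(T_x(\om f)-\om_xT_xf\big)+T_xr_f+\cD_xf .
\]
If $\nu_f\ne0$, then $f\in S^0$ and
\[
T_x(\om f)-\om_xT_xf=\big(T_x(\om f)-\om_xf_x\big)-\om_x(T_xf-f_x).
\]
Both parts are controlled by the second bound in \eqref{eq:T}, since $\om\in S^{k-1}$. Together with \eqref{eq:Dfinal} this shows that $\tn{\cL T_xf-i\nu_f\om_xT_xf}_x\le Cc_f$.

It remains to quantise. We have $\mathcal Qf\in S^0$ with $\|\mathcal Qf\|_M\le Cc_f$, and the first part of \eqref{eq:quantum} applies to $T_xf-f_x$. If $\nu_f\ne0$, its second part applies to $T_xf$. Now \eqref{eq:eom} follows from \eqref{eq:moyal}.
\end{proof}

\subsection{A-priori estimate with exponential weights}\label{sec:apriori}
Fix $\psi:\La\to\R$ with $|\psi(x)-\psi(y)|\le\mu\,d(x,y)$. For a bounded self-adjoint operator $B$ define
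\begin{gather*}
N_x(B)=\|[B,a_x]\|+\|[B,\Omega_x]\|+\sup_{\|f\|_M\le1}\|[B,\Op_xf]\|,\\
\cN(B)=\max_{x\in\La}e^{\psi(x)}N_x(B).
\end{gather*}
The supremum includes symbols depending on $n_x$. By \eqref{eq:relbd}, the operators $a_x$ and $\Omega_x$ are $H$-bounded with relative bound zero. Their commutators with $B$ are taken as forms on the domain $D(H)$, which contains the Schwartz space and is a core for $a_x$.

\begin{lemma}\label{lem:equiv}
Suppose that $\cN(B)<\infty$. Then
\begin{equation}\label{eq:prod}
\|[B,\Op g]\|\le\|g\|_x\,e^{-\psi(x)}\,\cN(B)
\end{equation}
for all $x$ and $g$. Moreover, for small $\ve$, the quantity
\[
\tilde\cN(B)=\max_{x\in\La}e^{\psi(x)}\Big(\|[B,n_x]\|+\sum_{f\in\cG}\|[B,\Op T_xf]\|\Big)
\]
satisfies $C^{-1}\cN(B)\le\tilde\cN(B)\le C\cN(B)$.
\end{lemma}

\begin{proof}
For a product $g=\prod_{y\in X}f_y$, the Leibniz rule and \eqref{eq:Theta} give
\[
\|[B,\Op g]\|\le|X|\,(\Theta/2)^{|X|}\prod_{y\in X}\|f_y\|_M\;\max_{y\in X}N_y(B).
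\]
Since $|X|\le2^{|X|}$ and $N_y(B)\le e^{\mu d(x,y)-\psi(x)}\cN(B)$, summation yields \eqref{eq:prod}.

By \eqref{eq:close} and \eqref{eq:prod}, replacing each $T_xf$ by $f_x$ changes $\tilde\cN(B)$ by at most $C\ve\cN(B)$. After this replacement the bracket is clearly at most $CN_x(B)$. It is also at least $C^{-1}N_x(B)$. Indeed, we have $g_j=\sum_\ell g_{j,\ell}$, every symbol at $x$ has the form $f_0+n_xf_1$, and Theorem~\ref{thm:comp} applies to $f_0$ and $f_1$. The error $C\ve\cN(B)$ is finite and can be absorbed.
\end{proof}

\begin{prop}\label{prop:apriori}
For small $\ve$, every bounded self-adjoint $B$ and all $t\in\R$,
\begin{equation}\label{eq:apriori}
\cN(\tau_t(B))\le Ce^{C|t|}\,\cN(B).
\end{equation}
Moreover, $U_t$ preserves the domain of $a_x$, and
\begin{equation}\label{eq:growth}
\|\tau_t(a_x)-a_x\|\le C(1+|t|).
\end{equation}
\end{prop}

\begin{proof}
Fix $x$ and $f\in\cG$. Write $\nu=\nu_f$, $A=\Op T_xf$ and $R=\Op\rho_{x,f}$, so that $\|R\|\le Cc_f$.

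Suppose first that $\nu=0$. Then $A$ and $A^*$ are $H$-bounded, and the Schwartz space is a core for $H$. So \eqref{eq:eom} extends to $D(H)\times D(H)$. Differentiating $\langle U_{-t}\varphi,AU_{-t}\varphi'\rangle$ for $\varphi,\varphi'\in D(H)$ gives
\begin{equation}\label{eq:duh0}
\tau_t(A)=A+\int_0^t\tau_s(R)\,ds\qquad\text{on }D(H).
\end{equation}
Take $f=\al$ and $f=\om$, and use \eqref{eq:close}. It follows that $\tau_t(a_x)-a_x$ and $\tau_t(\Omega_x)-\Omega_x$ have norm at most $C(1+|t|)$. This proves \eqref{eq:growth}, and the statement on the domain follows because $D(H)$ is a core for $a_x$.

Assume from now on that $\cN(B)<\infty$, and put $B_t=\tau_{-t}(B)$. Then $\|[B_t,A]\|=\|[B,\tau_t(A)]\|$. By what we have just shown, $t\mapsto\cN(B_t)$ is locally bounded. It is measurable, being a supremum of continuous functions.

Now let $\nu\ne0$. Then $\|A\|\le Cc_f$. By the Kato--Rellich theorem, $H^\nu=H-\hbar\nu\Omega_x$ is self-adjoint on $D(H)$. Let $U_t^\nu=e^{itH^\nu/\hbar}$ and $W_t=U_tU^\nu_{-t}$. Equation \eqref{eq:eom} says that $\frac i\hbar(H^\nu A-AH)=R$, and it extends to $D(H)\times D(H)$. Differentiating $U_t^\nu AU_{-t}$ weakly, we obtain
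\begin{equation}\label{eq:duh1}
\tau_t(A)=W_t\Big(A+\int_0^tW_s^*\,\tau_s(R)\,ds\Big).
\end{equation}
Thus the unbounded frequency enters only through the unitary $W_t$. For $\varphi\in D(H)$ we have $\frac d{dt}W_t\varphi=i\nu\,U_t\Omega_xU^\nu_{-t}\varphi$. Hence, as forms on $D(H)$,
\[
\frac d{dt}W_t^*BW_t=i\nu\,U_t^\nu\,[B_t,\Omega_x]\,U^\nu_{-t},
\]
and for $t\ge0$,
\[
\|[B,W_t]\|=\|[B,W_t^*]\|\le|\nu|\int_0^t\|[B_s,\Omega_x]\|\,ds .
\]

Let $0\le t\le1$ and take the commutator of \eqref{eq:duh0} or \eqref{eq:duh1} with $B$. In both cases
\begin{align*}
\|[B_t,A]\|&\le\|[B,A]\|+\int_0^t\Big(C|\nu|c_f\,\|[B_s,\Omega_x]\|+\|[B_s,R]\|\Big)\,ds\\
&\le\|[B,A]\|+C(1+|\nu|)\,c_f\,e^{-\psi(x)}\int_0^t\cN(B_s)\,ds,
\end{align*}
where we used \eqref{eq:prod} in the second line. Sum over $f\in\cG$, and note that $\|[B_t,n_x]\|$ does not depend on $t$. This gives
\[
\tilde\cN(B_t)\le\tilde\cN(B)+C\int_0^t\cN(B_s)\,ds .
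\]
By Lemma~\ref{lem:equiv} and Gronwall's inequality, $\cN(B_t)\le C\cN(B)$ for $0\le t\le1$. Negative times are treated in the same way. Iterating over unit time intervals proves \eqref{eq:apriori}.
\end{proof}

\subsection{Light cone estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $L\ge1$ substitute $q=Lq'$ and $p=L^kp'$. This is implemented by a unitary dilation, and $p'=-i\hbar\,\partial_{q'}$ with $\hbar=L^{-k-1}$. We get $H_\La=L^{2k}H'_\La$, where $H_\La'$ has potential $L^{-2k}V(Lq')$ and coupling $L^{2-2k}K$. Moreover,
\[
e^{itH_\La}=e^{it'H'_\La/\hbar},\qquad t'=L^{k-1}t .
\]
Choose $L$, depending only on $V$ and $\|K\|_\mu$, so large that the new model satisfies Assumption~\ref{ass:small} and its coupling has norm at most $\ve^2$. The substitution changes $\|f\|_M$ by a factor depending only on $L$, $k$ and $M$. So it is enough to treat the rescaled model.

For (i) we may assume that $Y=\La\setminus\La'$ is not empty. Take $\psi=\mu\,d(\cdot,Y)$, and let $B$ be the self-adjoint unitary which flips the switches at all sites of $Y$. It commutes with all $a_y$ and $\Omega_y$, and with every operator at a site outside $Y$. Thus $N_y(B)\le C\mathbf 1_Y(y)$, and $\cN(B)\le C$. By Proposition~\ref{prop:apriori},
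\[
\|B\,\tau_t(\Op_xf)\,B-\tau_t(\Op_xf)\|=\|[\tau_{-t}(B),\Op_xf]\|\le C\,\|f\|_M\,e^{C|t|-\mu d(x,Y)} .
\]
In the sector $n\equiv1$ the operator on the left is $\tau^{\La'}_t(\Op_xf)-\tau_t^\La(\Op_xf)$. This proves (i).

For (ii), apply (i) with $\La'=\La\setminus Y$, and note that $\tau_t^{\La'}(\Op_xf)$ commutes with every bounded operator on $\cH_Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:state}]
We work in the rescaled model, in which $\hbar$ is now fixed. For $N\ge1$ let $\Pi$ be the spectral projection of $a_x$ on $[-N,N]$. Then
\[
\|a_x^l\,\Pi A\Pi\,a_x^l\|\le N^{2l}\|A\|\qquad\text{for all }l\ge0 .
\]
The norms $\|a^l\varphi\|$ generate the topology of $\cS$. By the kernel theorem, $\Pi A\Pi=\Op_xf$ for a Schwartz function $f$ with $\|f\|_M\le CN^{l_0}\|A\|$, for some fixed $l_0$.

Let $\varrho_t$ be the state at time $t$ under either of the two dynamics. By \eqref{eq:relbd} and \eqref{eq:growth},
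\[
(\tr\varrho_t\,a_x^2)^{1/2}\le C\big(1+|t|+\sqrt E\big),
\]
and so, by the Cauchy--Schwarz and Chebyshev inequalities,
\[
|\tr\varrho_t(A-\Pi A\Pi)|\le2\|A\|\big(\tr\varrho_t(1-\Pi)\big)^{1/2}\le\frac{C\|A\|}N\big(1+|t|+\sqrt E\big).
\]
Put $\Delta=\mu d(x,\La\setminus\La')-v|t|$. By Theorem~\ref{thm:main}(i), the quantity to be estimated is at most
\[
C\|A\|\Big(N^{l_0}e^{-\Delta}+N^{-1}\big(1+|t|+\sqrt E\big)\Big).
\]
If $\Delta\ge0$, the choice $N=e^{\Delta/(l_0+1)}$ gives the claim with $c=1/(l_0+1)$. If $\Delta<0$, the trivial bound $2\|A\|$ suffices.
\end{proof}

\end{document}
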